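# The Gromov–Hausdorff limit and the diameter of random complex submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the large-scale intrinsic geometry of the zero set of a Gaussian holomorphic section of high degree. Distances measured along the zero set converge uniformly to $\kappa$ times the ambient distances, where $\kappa>1$ depends only on the dimension and codimension. In particular the intrinsic diameter converges to a deterministic constant, which answers a question of Ancona and Gayet. For random plane curves this constant lies in $(\pi/2,2\pi/3]$. The number $\kappa$ is a time constant of the zero set of independent Gaussian entire functions. The main obstacle is that nearby points of the zero set might be joined only by long detours.

## 1. Introduction

### 1.1. Random complex submanifolds

Let $X$ be a compact connected complex manifold of dimension $n\ge2$. Let $L\to X$ be a Hermitian holomorphic line bundle with positive curvature, and let $E\to X$ be a Hermitian holomorphic vector bundle of rank $r$, where $1\le r\le n-1$. Put $m=n-r$. The curvature of $L$ defines a Kähler metric $g$ on $X$. Given an $L^2$-orthonormal basis $(S_j)$ of $H^0(X,E\otimes L^d)$ and independent standard complex Gaussians $(\xi_j)$, set
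$$
s_d=\sum_j\xi_jS_j,\qquad Z_d=\{x\in X: s_d(x)=0\}.
$$
For large $d$, the theorems of Bertini and Lefschetz–Sommese show that $Z_d$ is almost surely a connected complex submanifold of dimension $m$. We write $\operatorname{dist}_{Z_d}$ for the distance of the induced Riemannian metric, that is, the least length of a path *inside* $Z_d$.

The basic example is $X=\mathbb{CP}^2$ with the Fubini–Study metric of diameter $\pi/2$, with $L=\mathcal O(1)$ and $E$ trivial of rank one. Then $Z_d$ is a random plane curve of degree $d$.

### 1.2. Background and statement of the main result

Shiffman and Zelditch [SZ] proved that random zero sets equidistribute in $X$. Much less is known about their intrinsic geometry. Bogomolov [Bog] showed that the intrinsic diameters of plane curves are unbounded as the degree grows, and Feng and Schumacher [FS] bounded them by a power of the degree. Gayet [Ga] and Ancona and Gayet [AG1, AG2] studied the random model, and estimated the systole, the curvature, the Cheeger constant and the spectral gap. For the diameter, [AG1] gives the deterministic bound
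$$
\operatorname{diam}Z_d\le Cd^{3r}.\tag{1.1}
$$
We know of no better published bound, even in probability. The law of the diameter is posed as an open question in [AG1, §1], by analogy with Mirzakhani's results [Mi] on random hyperbolic surfaces. We determine its limit, and that of the whole distance function.

**Theorem 1.1.** *There is a constant $\kappa=\kappa(n,r)$, independent of $X$, $L$ and $E$, with*
$$
1<\kappa\le\frac{\Gamma(m+\frac12)\,\Gamma(n+1)}{\Gamma(m+1)\,\Gamma(n+\frac12)},\tag{1.2}
$$
*such that, as $d\to\infty$,*
$$
\max_{x,x'\in Z_d}\big|\operatorname{dist}_{Z_d}(x,x')-\kappa\operatorname{dist}_X(x,x')\big|\longrightarrow0\quad\text{in }L^p\text{ for every }p<\infty.\tag{1.3}
$$
*Moreover, $(Z_d,\operatorname{dist}_{Z_d})$ converges in probability to $(X,\kappa\operatorname{dist}_X)$ in the Gromov–Hausdorff sense, and $\operatorname{diam}Z_d\to\kappa\operatorname{diam}X$ in every $L^p$, $p<\infty$.*

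For hypersurfaces the upper bound in (1.2) equals $2n/(2n-1)$. Thus the diameter of a random plane curve tends to a constant in $(\pi/2,2\pi/3]$. We do not determine the exact value of $\kappa$ or the fluctuations around the limit.

We follow the scheme by which Kabluchko and Wigman [KW], extending the method of Nazarov and Sodin [NS], counted the components of random lemniscates. One passes to a stationary, non-Gaussian object built from Gaussian entire functions, and obtains the constant from a sub- or superadditive ergodic theorem. One then returns to finite degree by a functional limit theorem, with uniform integrability coming from an estimate on degenerate local configurations.

For distances, two more ingredients are needed. First, nearby points must be shown to be connected locally. For this we localise the Morse-theoretic proof of the Lefschetz theorem [AF, Bo], using quantitative transversality in the spirit of [Do]. A related gradient flow appears in [NSV]. Second, the integral-geometric sandwich of [KW] cannot control a shortest path, which may seek out an exceptional part of $X$. We replace it by a renormalisation argument of a kind familiar from first-passage percolation [GK, AP], with a white-noise truncation as in [MV].

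### 1.3. Outline of the paper

#### 1.3.1. The stationary zero set

Let $G=(G_1,\dots,G_r):\mathbb C^n\to\mathbb C^r$ consist of independent Gaussian entire functions with covariance $\mathbb E[G_i(u)\overline{G_i(v)}]=e^{u\cdot\bar v}$. We write $Z(t)$ for the zero set of a map $t$. The set $Z(G)$ is the scaling limit of $Z_d$.

#### 1.3.2. Notation for balls and charts

Euclidean balls are denoted by $B(u,R)$, and we put $w(u)=e^{|u|^2/2}$. The constants $C,c>0$ may depend on $X,L,E$ and on an exponent $p$, but not on $d$, $R$ or any point. The degree $d$ is always large.

Multiplying $g$ by a constant does not affect Theorem 1.1. We normalise it so that each $z\in X$ has holomorphic coordinates $\zeta$ centred at $z$, orthonormal at $z$, and a holomorphic frame of $L$ with squared norm $\exp(-|\zeta|^2+O(|\zeta|^3))$. We also choose a holomorphic frame of $E$ that is unitary at $z$. All choices can be made with bounds uniform in $z$.

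Put $\rho=\sqrt d\operatorname{dist}_X$ and $\rho_Z=\sqrt d\operatorname{dist}_{Z_d}$, and let $B_d(z,R)$ denote the $\rho$-balls. In the coordinate $u=\sqrt d\,\zeta$, the section $\hat s=(\pi/d)^{n/2}s_d$ is a holomorphic $\mathbb C^r$-valued map $t_{d,z}(u)$. On $|u|\le30(\log d)^3$ the chart is $(1+o(1))$-bi-Lipschitz for $\rho$, and $|\hat s|=(1+o(1))|t_{d,z}|/w$. In the stationary model, $\rho$ is the Euclidean distance and $\rho_Z$ is the intrinsic distance of $Z(G)$.

In either model, let $N(z)$ be the set of points of the zero set nearest to $z$. Define
$$
T(z,z')=\sup\{\rho_Z(x,x'):x\in N(z),\ x'\in N(z')\}.
$$
The function $T$ is symmetric, satisfies the triangle inequality, and equals $\rho_Z$ on the zero set. We write $T_d$ for it on $X$.

#### 1.3.3. The time constant

The following analogue of the shape theorems in [CD, LW] defines $\kappa$. It is proved in Section 2.

**Theorem 1.2.** *Almost surely $Z(G)$ is a connected complex submanifold. There is a constant $\kappa\in[1,\infty)$ such that $\mathbb E\,T(0,\ell e)/\ell\to\kappa$ as $\ell\to\infty$ for every unit vector $e$, and*
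$$
\Theta_\ell:=\frac1\ell\sup_{u,v\in\bar B(0,\ell)}\big|T(u,v)-\kappa|u-v|\big|\longrightarrow0\quad\text{in probability}.
$$

#### 1.3.4. Estimates for local detours

Throughout the paper, $R$ is a large parameter and
$$
\tau=e^{-\sqrt R},\qquad\eta=\tau^{10}.
$$
For a complex $r\times n$ matrix $A$ let $\sigma(A)=\min_{|v|=1}|A^*v|$. Call a holomorphic $\mathbb C^r$-valued map $t$ *$R$-regular* if
$$
|t|\le Rw\quad\text{and}\quad|t|+\sigma(\nabla t)\ge\tau w\quad\text{on }\bar B(0,20R).
$$
Call it *$R$-tame* if these inequalities hold on $\bar B(0,10R)$ with $2R$ and $\tau/2$ in place of $R$ and $\tau$. Every sufficiently small holomorphic perturbation of a regular map is tame. Cauchy's estimates on balls of radius $1/R$ show that a tame map satisfies
$$
\|\nabla^kt\|\le CR^{k+1}w\quad\text{on }B(0,10R-1),\qquad k=1,2.\tag{1.4}
$$

**Proposition 1.3.** *The probability that $G$ is not $R$-regular is at most $Ce^{-\sqrt R}$. The same bound holds for $t_{d,z}$ when $R\le(\log d)^3$.*

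**Proposition 1.4.** *Let $R$ be large and let $t$ be $R$-tame. Put $\Omega=\{u\in B(0,10R-2):|t(u)|\le\eta w(u)\}$.*

*(a) Every point of $\Omega$ is within $\tau^8$ of $Z(t)$.*

*(b) If $\gamma$ is a path in $\Omega$ whose ends are within $\tau^7$ of points $x,x'\in Z(t)$, then $x$ and $x'$ are joined in $Z(t)\cap B(0,10R)$ by a path of length at most $(1+\tau)|\gamma|+\tau$.*

**Proposition 1.5.** *Let $R$ be large and let $t$ be $R$-regular. Then $Z(t)$ meets $B(0,3R/2)$. Any two points of $Z(t)\cap B(0,2R)$ are joined in $Z(t)\cap B(0,10R)$ by a path of length at most $CR^{2n}$.*

Theorem 1.1 is deduced in Section 3. The three propositions are proved in Section 4.

## 2. Properties of the stationary zero set

### 2.1. Stationarity and mixing

For $a\in\mathbb C^n$ put
$$
(\theta_aG)(u)=e^{-u\cdot\bar a-|a|^2/2}\,G(u+a).
$$
A comparison of covariances shows that $\theta_aG$ has the same law as $G$, and so does $G\circ U$ for unitary $U$. Since $Z(\theta_aG)=Z(G)-a$, the law of $Z(G)$ is invariant under all unitary motions.

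For a unit vector $e$ and $k\in\mathbb N$ we have $\theta_e^k=\theta_{ke}$. The covariance of $\theta_aG_i(u)$ with $G_i(v)$ is $e^{-u\cdot\bar a-|a|^2/2+(u+a)\cdot\bar v}$, which tends to zero as $|a|\to\infty$. Hence $\theta_e$ is mixing, by the argument of [KW, §2.2].

### 2.2. Moments and equicontinuity

The next lemma concerns both models. In the first, $Y=X$ and $\ell=\sqrt d$. In the second, $Y=\bar B(0,\ell)\subset\mathbb C^n$ with $\ell\ge1$.

**Lemma 2.1.** *For $p\ge4n$ and $1/\ell\le\varepsilon\le1$,*
$$
\|T(z,z')\|_{L^p}\le C(1+\rho(z,z')),\tag{2.1}
$$
$$
\Big\|\sup_{z,z'\in Y,\ \rho(z,z')\le\varepsilon\ell}T(z,z')\Big\|_{L^p}\le C\ell\sqrt\varepsilon.\tag{2.2}
$$

*Proof.* Let $D(z)$ be the supremum of $T(z',z'')$ over $z',z''$ within $\rho$-distance $1$ of $z$. Suppose that $t_{d,z}$, respectively $\theta_zG$, is $R$-regular. By Proposition 1.5, the nearest points involved lie in the chart ball $B(0,2R)$, and $D(z)\le CR^{2n}$. Proposition 1.3 therefore gives
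$$
\mathbb P\big(D(z)>CR^{2n}\big)\le Ce^{-\sqrt R}.
$$
On $X$ this is restricted to $R\le(\log d)^3$. However, (1.1) gives $D(z)\le Cd^{3r+1/2}$ almost surely, and $e^{-(\log d)^{3/2}}$ decays faster than every power of $d$. Thus $\|D(z)\|_{L^p}\le C$ in both models. Summing along a geodesic gives (2.1).

For (2.2), let $\Lambda_k$ be a maximal $2^{-k}\ell$-separated subset of $Y$. We let $2^{-k}$ range from about $\varepsilon$ down to about $1/\ell$. There are at most $C2^{2nk}$ pairs in $\Lambda_k\times(\Lambda_k\cup\Lambda_{k+1})$ at distance at most $8\cdot2^{-k}\ell$. By (2.1), the maximum of $T$ over these pairs has $L^p$ norm at most
$$
C2^{2nk/p}2^{-k}\ell\le C2^{-k/2}\ell.
$$
The maximum of $D$ over the finest net has norm at most $C\ell^{2n/p}\le C\ell\sqrt\varepsilon$. Join each point to the coarsest net through successive nets, and sum these bounds over $k$. ∎

### 2.3. Proof of Theorem 1.2

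By Proposition 1.3 and the Borel–Cantelli lemma, $G$ is almost surely $R$-regular for all large integers $R$. So $Z(G)$ is smooth, and Proposition 1.5 shows that it is nonempty and connected.

The array $T(je,ke)$, $0\le j<k$, is subadditive and stationary under $\theta_e$. It is integrable by (2.1). Kingman's theorem [Ki] and ergodicity give $T(0,ke)/k\to\kappa$ almost surely and in $L^1$, with $\kappa$ a finite constant. Unitary invariance shows that $\kappa$ does not depend on $e$. We have $\kappa\ge1$ because $\rho_Z\ge\rho$ and the distance from $ke$ to $Z(G)$ has a law independent of $k$.

By (2.1) the convergence in $L^1$ extends to non-integer $k$. By stationarity, $T(\ell u,\ell v)/\ell\to\kappa|u-v|$ in $L^1$ for fixed $u,v$. Apply this on a finite $\varepsilon$-net of $\bar B(0,1)$, use (2.2) for the remaining points, and let $\varepsilon\to0$. This gives $\Theta_\ell\to0$ in probability. ∎

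### 2.4. The upper bound on $\kappa$

Write $Z=Z(G)$, let $P_u$ be the orthogonal projection onto $T_uZ$, and put $\hat u=u/|u|$. The function $f=T(0,\cdot)$ is $1$-Lipschitz on $Z$. The difference $\varphi=f-\kappa|u|$ satisfies $|\varphi|\le\ell\Theta_\ell$ on $Z\cap B(0,\ell)$.

Fix a nonzero $\chi\in C_c^\infty(B(0,1)\setminus\{0\})$ with $\chi\ge0$, and set $V(u)=\chi(u/\ell)\hat u$. Complex submanifolds are minimal, so
$$
\int_Z\langle\nabla^Z\varphi,V\rangle=-\int_Z\varphi\operatorname{div}_ZV.
$$
Here $|\operatorname{div}_ZV|\le C/\ell$ and $\langle\nabla^Z\varphi,\hat u\rangle\le|P_u\hat u|-\kappa|P_u\hat u|^2$. Consequently
$$
\int_Z\chi(u/\ell)\big(\kappa|P_u\hat u|^2-|P_u\hat u|\big)\le C\min(1,\Theta_\ell)\operatorname{vol}(Z\cap B(0,\ell)),\tag{2.3}
$$
where the bound with $1$ in place of $\Theta_\ell$ is trivial.

The volume of $Z$ in a unit cube has finite positive mean, by the Kac–Rice formula. By stationarity, the variables $\ell^{-2n}\operatorname{vol}(Z\cap B(0,\ell))$ are therefore uniformly integrable. So the right side of (2.3) has expectation $o(\ell^{2n})$.

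The intensity measure of the pairs $(u,T_uZ)$ is invariant under unitary motions. It is thus a positive multiple of the product of Lebesgue measure and Haar measure on the Grassmannian. The left side of (2.3) therefore has expectation $c\ell^{2n}(\kappa\,\mathbb E\beta-\mathbb E\sqrt\beta)$, where $\beta$ has the law $\mathrm{Beta}(m,r)$. Hence $\kappa\le\mathbb E\sqrt\beta/\mathbb E\beta$, which is the upper bound in (1.2).

## 3. Proof of Theorem 1.1

### 3.1. Functional limit theorem

The covariance of $s_d$ is the Bergman kernel $\Pi_d$ of $E\otimes L^d$. We use two standard facts about it.

**(B1)** By the near-diagonal expansion [DLM], the covariance of $t_{d,z}$ converges to $e^{u\cdot\bar v}\mathrm{Id}$, locally uniformly in $u,v$ and uniformly in $z$.

**(B2)** By [MM, Theorem 1], $|\Pi_d(y,y')|\le Cd^ne^{-c\rho(y,y')}$ for all $y,y'\in X$.

Local bounds on second moments make Gaussian holomorphic maps tight, as in [KW, §3.1]. So (B1) implies that for every sequence $z_d\in X$,
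$$
t_{d,z_d}\longrightarrow G\quad\text{in law, for locally uniform convergence.}\tag{3.1}
$$

By (B1), the $1$-jet of $t_{d,y}$ at $0$ has covariance $\mathrm{Id}+o(1)$. Recentring the chart changes the weighted $1$-jet by a block-triangular matrix whose diagonal blocks are almost unitary. Hence, for $t=t_{d,z}$ and $|u|\le30(\log d)^3$,
$$
\frac{t(u)}{w(u)}\text{ has bounded variance, and }\frac{(t(u),\nabla t(u))}{w(u)}\text{ has bounded density.}\tag{3.2}
$$
The same holds for $t=G$ and all $u$.

### 3.2. Local convergence

**Lemma 3.1.** *For fixed $k>0$,*
$$
\limsup_{d\to\infty}\ \sup_{\rho(z,z')=k}\mathbb E\,T_d(z,z')\le\mathbb E\,T(0,ke).
$$

*Proof.* Take pairs $(z_d,z_d')$ at distance $k$. Along a subsequence, the coordinate of $z'_d$ in the chart at $z_d$ tends to some $v$ with $|v|=k$. By (3.1) and Skorokhod's theorem, we may assume that $t_{d,z_d}\to G$ almost surely. The map $G$ is transversal to zero, so the zero sets converge locally in the Hausdorff sense. Hence any $x_d\in N(z_d)$ and $x_d'\in N(z'_d)$ converge, along a further subsequence, to points $x\in N(0)$ and $x'\in N(v)$.

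Let $\gamma$ be a path from $x$ to $x'$ in $Z(G)$. Choose an arbitrarily large $R$ such that $G$ is $R$-regular and $\gamma\subset B(0,R)$. For large $d$, the map $t_{d,z_d}$ is tame and is bounded by $\eta w$ on $\gamma$. Proposition 1.4(b) gives
$$
\limsup\rho_Z(x_d,x_d')\le(1+\tau)|\gamma|+\tau.
$$
Thus $\limsup T_d(z_d,z_d')\le T(0,v)$ almost surely. These variables are uniformly integrable by (2.1), and the lemma follows. ∎

### 3.3. Upper bound in Theorem 1.1

Fix $z,z'\in X$. Divide a minimising geodesic between them into pieces of $\rho$-length $k$ and one shorter piece. Apply the triangle inequality, Lemma 3.1 and (2.1). Then let $k\to\infty$, using Theorem 1.2. This gives
$$
\limsup_{d\to\infty}\frac{\mathbb E\,T_d(z,z')}{\sqrt d}\le\kappa\operatorname{dist}_X(z,z').\tag{3.3}
$$

### 3.4. Lower bound in Theorem 1.1

For $a>1$, an *$(R,a)$-crossing* is a path of length at most $aR$ whose ends are at distance exactly $R$. Let $\pi(R,a)$ be the probability that the set $\{u\in\bar B(0,2R):|G(u)|\le\eta w(u)\}$ contains an $(R,a)$-crossing.

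**Lemma 3.2.** *For each $\varepsilon\in(0,1)$ there are $\delta>0$ and $R_0$ with the following property. If $R\ge R_0$, $a>1$ and $\pi(R,a)\le\delta$, then with probability tending to one, all $x,x'\in Z_d$ satisfy*
$$
\rho_Z(x,x')\ge\big(1+(1-\varepsilon)(a-1)\big)\big(\rho(x,x')-2R(\log d)^2\big).
$$

*Proof.* We fix $\delta$ in Step 2, and then take $R_0$ large in terms of $\delta$. Say that $z\in X$ is *$\lambda$-fast* for a section $s$ if $\{|s|\le\lambda\}\cap\bar B_d(z,2R)$ contains an $(R,a)$-crossing for the metric $\rho$. By the Arzelà–Ascoli theorem, the existence of a crossing passes to locally uniform limits. So (3.1) gives, for large $d$ and all $z$,
$$
\mathbb P(z\text{ is }\eta\text{-fast for }\hat s)\le2\delta.\tag{3.4}
$$

*Step 1: decoupling.* Write $s_d=\Pi_dW$, where $W$ is a complex white noise on $X$ with values in $E\otimes L^d$. Put
$$
\hat s^z=(\pi/d)^{n/2}\,\Pi_d\big(\mathbf 1_{B_d(z,4R)}W\big),\qquad e^z=\hat s-\hat s^z.
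$$
Both are holomorphic sections. Call $z$ *noisy* if $|e^z|>\eta/2$ somewhere on $\bar B_d(z,2R)$. Call $z$ *open* if it is $\eta/2$-fast for $\hat s^z$.

Let $z_1,\dots,z_k$ be $8R$-separated, and measure volumes in the rescaled metric. Consider the operator sending $W$ to the restrictions of the $e^{z_i}$ to the disjoint balls $B_d(z_i,3R)$. By (B2), its kernel is bounded by $Ce^{-c\rho}\mathbf 1_{\{\rho\ge R\}}$. Schur's test bounds its squared norm by $\mu=Ce^{-cR}$. Its squared Hilbert–Schmidt norm is at most $CkR^{2n}\mu$. It follows that
$$
S:=\sum_i\|e^{z_i}\|^2_{L^2(B_d(z_i,3R))}
$$
has the law of $\sum_j\lambda_j|\xi_j|^2$, with $\lambda_j\le\mu$ and $\sum_j\lambda_j\le CkR^{2n}\mu$. Hence $\mathbb E\,e^{S/(2\mu)}\le e^{CkR^{2n}}$.

By the submean inequality, each noisy point contributes at least $c\eta^2$ to $S$. Since $\eta^2=e^{-20\sqrt R}$, for $R\ge R_0$ we obtain
$$
\mathbb P(z_1,\dots,z_k\text{ are all noisy})\le\exp\big(CkR^{2n}-ck\eta^2/\mu\big)\le\delta^k.
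$$

An open point is noisy or $\eta$-fast for $\hat s$. By (3.4), a given point is therefore open with probability at most $3\delta$. The events that $z_1,\dots,z_k$ are open are independent, because they depend on the noise in disjoint balls.

Call $z$ *bad* if it is $0$-fast for $\hat s$. A bad point is noisy or open. If all the $z_i$ are bad, then at least half are noisy or at least half are open. Therefore
$$
\mathbb P(z_1,\dots,z_k\text{ are all bad})\le2(12\delta)^{k/2}.\tag{3.5}
$$

*Step 2: counting chains.* Let $\Lambda$ be a maximal $R/3$-separated subset of $(X,\rho)$. Then $|\Lambda|\le Cd^n$. For large $d$, every ball of radius $10R$ contains at most $K=K(n)$ points of $\Lambda$.

A *chain* is a sequence of distinct points of $\Lambda$ with consecutive distances at most $2R$. There are at most $Cd^nK^J$ chains with $J$ points. If such a chain has at least $\varepsilon J$ bad points, then at least $\varepsilon J/K$ of these form an $8R$-separated set.

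Choose $\delta$ so that $2K(12\delta)^{\varepsilon/(2K)}\le1/2$. By (3.5), the probability that some chain with $J\ge(\log d)^2$ points has at least $\varepsilon J$ bad points is at most
$$
Cd^n\sum_{J\ge(\log d)^2}2^{-J}\longrightarrow0.
$$
Assume from now on that there is no such chain.

*Step 3: cutting a path.* Let $\gamma$ be a rectifiable path in $Z_d$ from $x_0=x$ to $x'$. As long as $\rho(x_i,x')>R$, let $x_{i+1}$ be the last point of $\gamma$ in $\bar B_d(x_i,R)$. The process stops after $J$ steps, and $\rho(x,x')\le(J+1)R$. If $J<(\log d)^2$, there is nothing to prove.

The points $x_i$ are $R$-separated, and consecutive ones are at distance $R$. Choose $z_i\in\Lambda$ within $R/3$ of $x_i$. Then $z_0,\dots,z_{J-1}$ is a chain.

The arc of $\gamma$ from $x_i$ to $x_{i+1}$ has length at least $R$. Its initial part, up to the first point at distance $R$ from $x_i$, lies in $\bar B_d(z_i,2R)$. So this arc has length greater than $aR$ unless $z_i$ is bad. Hence
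$$
|\gamma|\ge JR\big(1+(1-\varepsilon)(a-1)\big),
$$
which proves the lemma. ∎

Suppose that $a=\kappa-\varepsilon>1$. We claim that $\pi(R,a)\to0$ as $R\to\infty$. If $G$ is $R$-regular and there is a crossing, Proposition 1.4 gives points $x,x'\in Z(G)\cap B(0,3R)$ with
$$
|x-x'|\ge R-2\tau^8,\qquad\rho_Z(x,x')\le(1+\tau)aR+\tau.
$$
For large $R$ this forces $\Theta_{3R}\ge\varepsilon/6$. The claim now follows from Theorem 1.2 and Proposition 1.3.

Apply Lemma 3.2 and let $\varepsilon\to0$. We obtain
$$
\max_{x,x'\in Z_d}\big(\kappa\operatorname{dist}_X(x,x')-\operatorname{dist}_{Z_d}(x,x')\big)\longrightarrow0\quad\text{in probability}.\tag{3.6}
$$
If $\kappa=1$, then (3.6) holds trivially.

### 3.5. Convergence of the distances

Apply Propositions 1.3 and 1.5 with $R=(\log d)^3$ at all points of a unit net of $(X,\rho)$. By a union bound, with probability tending to one,
$$
\max_{z\in X}\operatorname{dist}_X(z,Z_d)\le C(\log d)^3/\sqrt d.\tag{3.7}
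$$

Fix $z,z'\in X$ and put $\Delta_d(z,z')=T_d(z,z')/\sqrt d-\kappa\operatorname{dist}_X(z,z')$. Its negative part is bounded, and it tends to zero in probability by (3.6) and (3.7). By (3.3), $\limsup\mathbb E\,\Delta_d(z,z')\le0$. Hence $\Delta_d(z,z')\to0$ in $L^1$.

Use this on a finite $\varepsilon$-net of $X$, together with (2.2), and let $\varepsilon\to0$. This shows that $\sup_{z,z'}|\Delta_d(z,z')|\to0$ in probability. By (2.2), this supremum is bounded in every $L^p$, so it tends to zero in every $L^p$. Restricting to points of $Z_d$ proves (1.3). Together with (3.7), this gives the Gromov–Hausdorff convergence and the convergence of the diameter.

### 3.6. The strict inequality $\kappa>1$

We show that $\pi(R,1+\eta^2)\to0$ as $R\to\infty$. Suppose that $G$ is $R$-regular and that there is an $(R,1+\eta^2)$-crossing. The crossing lies in an ellipsoid whose foci are its ends and whose minor semiaxis is at most $R\eta$. So every point of the segment joining its ends is within $R\eta$ of the crossing. By (1.4), $|G|\le CR^3\eta\,w$ on that segment.

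Consequently there are a point $u$ in a fixed $\eta$-net of $\bar B(0,2R)$ and a vector $e$ in a fixed $\eta$-net of the unit sphere such that
$$
|G_1(u+je)|\le CR^3\eta\,w(u+je),\qquad j=0,\dots,2n-1.
$$
There are at most $CR^{2n}\eta^{-(4n-1)}$ pairs $(u,e)$. By Section 2.1, up to unimodular factors the $2n$ weighted values form a nondegenerate complex Gaussian vector whose law does not depend on $(u,e)$. So each pair has probability at most $C(R^3\eta)^{4n}$, and
$$
\pi(R,1+\eta^2)\le CR^{14n}\eta+Ce^{-\sqrt R}\longrightarrow0.
$$

Fix a large $R$ and apply Lemma 3.2 with $\varepsilon=1/2$. Comparing the result with (1.3) and (3.7) gives $\kappa\ge1+\eta^2/2$. This completes the proof of Theorem 1.1, subject to Propositions 1.3–1.5.

## 4. Proof of Propositions 1.3–1.5: dismissing long detours

### 4.1. Transversality: proof of Proposition 1.3

We may assume that $R$ is large. The submean inequality for $|t|^p$ on balls of radius $1/R$ gives
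$$
\sup_{B(0,21R)}(|t|/w)^p\le C^pR^{2n}\int_{B(0,22R)}(|t|/w)^p,
$$
where $C$ does not depend on $p$. By (3.2), the integrand has expectation at most $(Cp)^{p/2}$. Markov's inequality with $p=R$ shows that $|t|\le Rw$ on $B(0,21R)$ outside an event of probability $Ce^{-R}$. Outside this event, the bounds (1.4) hold on $B(0,21R-1)$.

Suppose in addition that $|t|+\sigma(\nabla t)<\tau w$ at some $u\in\bar B(0,20R)$. Then, throughout $B(u,\tau R^{-3})$,
$$
|t|\le C\tau w,\qquad\sigma(\nabla t)\le C\tau w,\qquad\|\nabla t\|\le CR^2w.\tag{4.1}
$$
If $\sigma(A)\le\varepsilon$, then some row of $A$ is within $\sqrt r\,\varepsilon$ of the span of the other rows. So by (3.2), the probability of (4.1) at a fixed point is at most
$$
R^C\tau^{2r}\tau^{2(n-r+1)}=R^C\tau^{2n+2}.
$$
The set of points of $B(0,21R)$ satisfying (4.1) thus has expected volume at most $R^C\tau^{2n+2}$. By Markov's inequality, it contains a ball of radius $\tau R^{-3}$ with probability at most $R^C\tau^2\le C\tau$. ∎

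### 4.2. Moving a path: proof of Proposition 1.4

Fix $u\in\Omega$. Put $\tilde t=t/w(u)$, $A=\nabla\tilde t(u)$ and $F=\ker A$. Tameness gives $\sigma(A)\ge\tau/3$. Let $A^+$ be the right inverse of $A$ with range $F^\perp$, and define
$$
\Phi(v)=\operatorname{pr}_Fv+A^+\tilde t(u+v),\qquad|v|<\tau^3.
$$
Then $\Phi(v)\in F$ exactly when $u+v\in Z(t)$. We have $|\Phi(0)|\le3\tau^9$, and (1.4) gives
$$
\|\nabla\Phi-\mathrm{Id}\|\le CR^3\tau^2\le\tau^{3/2}.
$$
So $\Phi$ is bi-Lipschitz with constants $1\pm\tau^{3/2}$, and its image contains $B(0,\tau^3/2)$. The point $u+\Phi^{-1}(0)$ proves (a).

Pull back segments of $F$ by $\Phi$. This shows that any two points $y,y'\in Z(t)\cap B(u,\tau^3/4)$ are joined in $Z(t)$ by a path of length at most $(1+3\tau^{3/2})|y-y'|$.

For (b), divide $\gamma$ into at most $|\gamma|\tau^{-4}+1$ arcs of length at most $\tau^4$. Move the interior division points onto $Z(t)$ using (a), and replace the ends by $x$ and $x'$. Join consecutive points as above. The total length is at most
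$$
(1+3\tau^{3/2})\big((1+2\tau^4)|\gamma|+4\tau^7\big)\le(1+\tau)|\gamma|+\tau.\qquad∎
$$

### 4.3. A local Lefschetz theorem

**Lemma 4.1.** *Let $R$ be large, let $t$ be $R$-tame, and let $R/2\le b\le3R$. Then $Z(t)$ meets $B(0,3b)$, and $Z(t)\cap B(0,b)$ lies in a single component of $Z(t)\cap B(0,3b)$.*

*Proof.* Put $f=|t|e^{-|u|^2/4}$ and $h=f^2$. Multiplying $t$ by $e^{\alpha\cdot u}$ preserves $Z(t)$ and adds a linear function to $\log h$. By Sard's theorem, an arbitrarily small $\alpha$ makes $\log h$ a Morse function off $Z(t)$. We may therefore assume that it is one, at the cost of replacing $2R$ and $\tau/2$ by $3R$ and $\tau/3$ in the definition of tameness. Consider the flow of $-\nabla h$ started in $B(0,b)$.

*The flow is confined.* Along it we have $f\le M:=3Re^{b^2/4}$. Suppose that $2b\le|u|\le3b$ and $0<f(u)\le M$. Then $|t|/w\le3Re^{-3b^2/4}$ at $u$. Since $|\nabla|t||\ge\sigma(\nabla t)$,
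$$
|\nabla f|\ge e^{-|u|^2/4}\big(\sigma(\nabla t)-\tfrac12|u||t|\big)\ge\tfrac14\tau e^{b^2}.
$$
A trajectory therefore travels a length of at most $4M\tau^{-1}e^{-b^2}<1$ in this shell. So it stays in $B(0,2b+1)$ for all time.

*Trajectories that tend to $Z(t)$.* By transversality and compactness, there are $f_0,c_0>0$ such that $|\nabla f|\ge c_0$ on $\{0<f\le f_0\}\cap\bar B(0,3b)$. Once $f<f_0$, the remaining length of a trajectory is at most $f/c_0$, and the trajectory converges to a point of $Z(t)$.

Let $U\subset B(0,b)$ be the set of starting points for which this happens. Then $U$ is open, and the length bound shows that the limit map
$$
\Upsilon:U\to Z(t)\cap B(0,3b)
$$
is continuous. The set $U$ contains $Z(t)\cap B(0,b)$, and $\Upsilon$ is the identity there.

*The remaining trajectories.* Each of them converges to one of the finitely many critical points of $h$ in $\{f\ge f_0\}\cap\bar B(0,3b)$. At such a point, the Levi form of $\log|t|^2$ vanishes on the complex subspace
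$$
V=\{v:\nabla t\,v\in\mathbb C\,t\},\qquad\dim_{\mathbb C}V\ge n-r+1\ge2.
$$
So the real Hessian $H$ of $\log h=\log|t|^2-|u|^2/2$ satisfies $H(v)+H(iv)<0$ for nonzero $v\in V$. A real subspace of $V$ on which $H\ge0$ therefore contains no complex line, and has real dimension at most $\dim_{\mathbb C}V$. Hence $H$ has at least two negative eigenvalues.

The stable manifolds of these critical points thus have codimension at least two. They cover the relatively closed set $B(0,b)\setminus U$, so $U$ is nonempty and connected. Therefore $\Upsilon(U)$ is a nonempty connected subset of $Z(t)\cap B(0,3b)$ that contains $Z(t)\cap B(0,b)$. ∎

### 4.4. Bounding the length: proof of Proposition 1.5

Lemma 4.1 with $b=R/2$ shows that $Z(t)$ meets $B(0,3R/2)$.

Let $q$ be the Taylor polynomial of $t$ of degree $k=\lceil400R^2\rceil$. Since $|t|\le Re^{200R^2}$ on $B(0,20R)$, Cauchy's estimates give $|t-q|\le e^{-R^2}$ on $B(0,11R)$. In particular $q$ is tame, and $|t-q|\le\eta w$ on $B(0,10R)$.

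The set $Y=Z(q)\cap B(0,10R)$ is a complex submanifold of dimension $m$. By Bézout's inequality, the irreducible components of $Z(q)$ that meet this ball have total degree at most $k^r$. An affine variety of dimension $m$ has volume at most $C\varrho^{2m}$ times its degree in a ball of radius $\varrho$. Hence
$$
\operatorname{vol}Y\le Ck^rR^{2m}\le CR^{2n}.\tag{4.2}
$$

We also use the classical lower bound on the volume of intrinsic balls in a minimal submanifold (see [CLY]). Let $y\in Y\cap B(0,9R)$. For $\varrho\le1$, let $v(\varrho)$ be the volume of the intrinsic ball of radius $\varrho$ about $y$. We have $\Delta_Y|u-y|^2=4m$, and $|u-y|\le\varrho$ on this ball. The divergence theorem and the coarea formula give $2m\,v(\varrho)\le\varrho\,v'(\varrho)$ for almost every $\varrho$. So $v(\varrho)/\varrho^{2m}$ is nondecreasing, and
$$
v(1/2)\ge c.\tag{4.3}
$$

Now let $x,x'\in Z(t)\cap B(0,2R)$. Proposition 1.4(a), applied to $q$, gives points $y,y'\in Y$ within $\tau^8$ of $x,x'$. By Lemma 4.1 with $b=3R$, they lie in one component $Y_0$ of $Y\cap B(0,9R)$.

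Take a maximal subset of $Y_0$ that is $1$-separated for the intrinsic distance of $Y$. By (4.2) and (4.3), it has at most $CR^{2n}$ points. The open intrinsic unit balls about these points cover the connected set $Y_0$. Hence $y$ and $y'$ are joined by a path $\gamma$ in $Y\cap B(0,9R+1)$ of length at most $CR^{2n}$.

Along $\gamma$ we have $|t|\le\eta w$. Proposition 1.4(b), applied to $t$, turns $\gamma$ into the required path from $x$ to $x'$. ∎
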